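\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\lam}{\lambda}
\newcommand{\Om}{\Omega}

\begin{document}

\title[Triple junctions without nondegeneracy]{Triple junctions on the plane without nondegeneracy hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study entire minimizing solutions of the Allen--Cahn system
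\[
\Delta u-W_u(u)=0,\qquad u:\R^2\to\R^m,
\]
when the wells of $W$ may be arbitrarily degenerate. For a continuous triple-well potential whose surface tensions satisfy the strict triangle inequalities, we construct a solution all of whose blow-down limits are triods. If $W\in C^\infty$, every bounded minimizing solution has a unique blow-down limit. No finite order of differentiability suffices for this in all target dimensions: for each $k$ we construct a $C^k$ potential with a minimizing triple junction that turns infinitely many times.
\end{abstract}

\maketitle

\section{Introduction}

We consider bounded entire solutions of
\begin{equation}\label{eq}
\Delta u-W_u(u)=0,\qquad u:\R^2\to\R^m,
\end{equation}
which join three phases at infinity. Our aim is to find out what survives of their theory when $W$ is not required to be quadratic near its wells. The hypotheses are the following.
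\begin{enumerate}
\item[(H1).] $W:\R^m\to[0,\infty)$ is continuous, $\{W=0\}=\{a_1,\dots,a_N\}$, and there is $M$ such that $W(tu)\ge W(u)$ for $t\ge1$ and $|u|\ge M$.
\item[(H2).] $N=3$, and the surface tensions $\sigma_{ij}=d(a_i,a_j)$ satisfy $\sigma_{ij}<\sigma_{ik}+\sigma_{kj}$ for distinct $i,j,k$. Here $d(p,q)$ is the infimum of $\int\sqrt{2W}\,ds$ over the curves joining $p$ to $q$.
\end{enumerate}
The energy associated with \eqref{eq} is
\[
J(u,\Om)=\int_\Om\Big(\frac12|\na u|^2+W(u)\Big)\,dx .
\]

\begin{definition}
A map $u\in H^1_{loc}(\Om;\R^m)$ is a \emph{minimizing solution} in $\Om$ if $J(u,\Om')\le J(u+v,\Om')$ for all $\Om'\Subset\Om$ and $v\in H^1_0(\Om';\R^m)$.
\end{definition}

For $W\in C^2$, a bounded minimizing solution solves \eqref{eq} classically. We write $u_R(x)=u(Rx)$ and identify $\R^2$ with $\C$. A \emph{blow-down limit} of $u$ is an $L^1_{loc}$ limit of $u_{R_n}$ with $R_n\to\infty$.

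Under (H2) there is a counterclockwise triangle $p_1p_2p_3$ with $|p_i-p_j|=\sigma_{ij}$. It defines three sectors and a family of \emph{triods},
\[
D_i=\{x:\ p_i\cdot x>p_j\cdot x\ \text{ for }j\ne i\},\qquad
T_0=\sum_{i=1}^3a_i\mathbf 1_{D_i},\qquad T_\Theta(x)=T_0(e^{-\ii\Theta}x).
\]
We prove three theorems.

\begin{theorem}\label{A}
Assume (H1) and (H2). There are a bounded entire minimizing solution $u$ and a continuous function $\Theta$ such that
\begin{equation}\label{conv}
u_R-T_{\Theta(R)}\to0\quad\text{in }L^1_{loc}(\R^2)\quad\text{as }R\to\infty .
\end{equation}
Moreover, uniformly for $\xi$ in compact subsets of $\mathbb S^1\cap D_i$,
\begin{equation}\label{rays}
\frac1R\int_0^R|u(se^{\ii\Theta(R)}\xi)-a_i|\,ds\to0 .
\end{equation}
\end{theorem}

\begin{theorem}\label{B}
Assume (H1) and one of the following conditions.
\begin{enumerate}
\item[a.] $W\in C^\infty(\R^m)$, or just $W\in C^k(\R^m)$ with $k\ge k_*m$, where $k_*$ is an absolute constant.
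\item[b.] Near each well, $W$ is H\"older continuous and $W(u)\ge c|u-a_i|^p$ for some $c,p>0$.
\item[c.] Near each well, $W$ is nondecreasing along the rays issuing from it.
\end{enumerate}
Then every bounded entire minimizing solution has a unique blow-down limit, which is constant on each of finitely many sectors with vertex $0$. In particular, if (H2) also holds, $\Theta$ can be taken constant in Theorem \ref{A}.
\end{theorem}

\begin{theorem}\label{C}
For every $k\ge2$ there are $m\le1000k$, a potential $W\in C^k(\R^m)$ satisfying (H1) and (H2) with $\sigma_{12}=\sigma_{23}=\sigma_{31}$, and a bounded entire minimizing solution for which \eqref{conv} holds with $\Theta$ continuous and
\[
\Theta(R)\ge c\log\log R\qquad\text{for large }R,\quad c>0 .
\]
Thus every rotation of $T_0$ is a blow-down limit of this solution.
\end{theorem}

By Theorems \ref{B} and \ref{C}, the number of derivatives of $W$ needed to force uniqueness of the blow-down grows linearly with $m$.

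The first entire triple junction was found by Bronsard, Gui and Schatzman \cite{BGS}, in a class of equivariant maps. Symmetry was removed by Alikakos and Geng \cite{AG,AG2} and, independently, by Sandier and Sternberg \cite{SS}. For potentials on $\R^2$ with positive definite Hessians at the wells, they obtained minimizing solutions that converge to triods along subsequences. Theorem \ref{A} gives this conclusion, which is part (d) of the main theorem of \cite{AG}, for continuous potentials and all $m$. The pointwise properties (a)--(c) of that theorem, from which (d) is deduced there, play no role here.

Still for nondegenerate wells, Geng proved that the blow-down is unique \cite{G1} and described the solution along its interfaces \cite{G2}. Junctions of four phases, again with nondegenerate wells and unique blow-down, are constructed in \cite{AFG,G3}. The case of equality in (H2) is treated in \cite{BSS}. Theorem \ref{B} contains the uniqueness theorem of \cite{G1}. To our knowledge, Theorem \ref{C} is the first example of a minimizing Allen--Cahn solution with more than one blow-down limit.

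We obtain no rate of convergence in Theorem \ref{B}, and we do not find the exact smoothness threshold for a given $m$. In particular, uniqueness remains open for $m=2$ and $W\in C^2$ when both b.\ and c.\ fail.

Let us describe the proofs. The usual tools, namely density estimates, the variational maximum principle and exponential decay (see \cite{AFS}), depend on the shape of the wells, and we use none of them.

For Theorem \ref{A} we follow the junction of a Dirichlet minimizer to smaller and smaller discs, recentering at each step. This scheme is due to Geng \cite[Section 3]{G3}; see also \cite{AFG}. We only have to check that in the plane it needs nothing beyond $\Gamma$-convergence.

For Theorem \ref{B} we use the potential $\psi$ of the stress-energy tensor. For scalar equations $\psi$ is convex by Modica's inequality, and Wang \cite{Wa} deduced uniqueness of the blow-down from this. For systems we only know that $\psi$ is subharmonic. Our first step is to show that $\na u$ concentrates on a small set. Smoothness of $W$ enters here through Yomdin's method for the quantitative Sard theorem \cite{YC}. The second step uses the Alexandrov--Bakelman--Pucci estimate to turn concentration and subharmonicity into convexity, up to a summable error.

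For Theorem \ref{C} we let infinitely long valleys of $W$ run into the wells. They follow a snowflake arc, as in Whitney's example of a function which is not constant on an arc of critical points \cite{Wy}. The solution travels along the valleys and thereby spreads an energy of order $R/\log R$ over $B_R$. To leading order this part of the solution minimizes a convex functional, which we choose so that it exerts a torque on the interfaces. The triod then turns by at least $c/\log R$ when $R$ is multiplied by a fixed large factor, and these angles are not summable. For harmonic maps, nonunique tangent maps were constructed by White \cite{Wh} by a different method.

Section \ref{s:pre} collects basic facts, and Section \ref{s:A} proves Theorem \ref{A}. Theorem \ref{B} is proved in Sections \ref{s:conc} and \ref{s:B}, and Theorem \ref{C} in Sections \ref{s:pot}--\ref{s:C}. The valleys are constructed in the Appendix.

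\section{Preliminaries}\label{s:pre}

We assume (H1) throughout. By $K$ we denote a closed ball of $\R^m$, centered at $0$, of radius at least $M$ and with the wells in its interior. Projection onto $K$ does not increase $J$, so Dirichlet problems with data in $K$ have $K$-valued minimizers. Unless we say otherwise, constants $c,C>0$ may depend on $W$ and $K$.

\begin{lemma}\label{basic}
If $u$ is a $K$-valued minimizing solution in $B_{r+2}(x)$, then $J(u,B_r(x))\le Cr$. A sequence of $K$-valued minimizing solutions in discs exhausting $\R^2$ has a subsequence converging locally uniformly to an entire minimizing solution.
\end{lemma}

\begin{proof}
The harmonic replacement $h$ of $u$ in a disc of radius $\rho\le2$ satisfies $\int|\na(u-h)|^2\le C\rho^2$. This bounds the energy in unit discs, and gives
\[
\int_{B_s(x)}|\na u|^2\le C\frac{s^2}{\rho^2}\int_{B_\rho(x)}|\na u|^2+C\rho^2,\qquad s<\rho\le1 .
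\]
The usual iteration proves the estimate for $r\le1$. For $r\ge1$, compare $u$ with $\chi u+(1-\chi)a_1$, where $\chi$ rises from $0$ to $1$ across $B_r(x)\setminus B_{r-1}(x)$.

Morrey's lemma now gives a local $C^{1/2}$ bound, so a subsequence $u_n$ converges locally uniformly to some $u$. Given a compact perturbation $v$ of $u$, compare $u_n$ with $v+\chi(u_n-u)$. Here $\chi$ rises across a thin annulus, around a large circle not charged by the limit of the energy measures. Letting $n\to\infty$ and then shrinking the annulus shows that $u$ is minimizing.
\end{proof}

Put $J_\e(v,\Om)=\int_\Om(\frac\e2|\na v|^2+\frac1\e W(v))$, so that $J_{1/R}(u_R,\Om)=R^{-1}J(u,R\Om)$. A \emph{partition} is a $BV_{loc}$ map $v$ with values in $\{W=0\}$. Its energy is
\[
P(v,\Om)=\sum_{i<j}\sigma_{ij}\,\mathcal H^1\big(\Om\cap\pa^*\{v=a_i\}\cap\pa^*\{v=a_j\}\big).
\]
It is \emph{minimizing} if it minimizes $P$ under changes in compactly contained discs. The following $\Gamma$-convergence theorem holds for continuous $W$.

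\begin{lemma}[Baldo \cite{Ba}; see also \cite{Am}]\label{gamma}
Let $B$ be a disc and $\e_n\to0$. A $K$-valued sequence with $J_{\e_n}(v_n,B)\le C$ has a subsequence converging in $L^1(B)$ to a partition $v$, and $P(v,B)\le\liminf J_{\e_n}(v_n,B)$ along it. Every partition $v$ has a $K$-valued \emph{recovery sequence}, that is, $v_n\to v$ in $L^1(B)$ and $J_{\e_n}(v_n,B)\to P(v,B)$.
\end{lemma}

\begin{lemma}\label{comp}
Let $\e_n\to0$, and let $v_n$ be $K$-valued and minimizing for $J_{\e_n}$ in $\Om$. Along a subsequence, $v_n$ converges in $L^1_{loc}$ to a minimizing partition $v$, the energy measures converge to $P(v,\cdot)$, and $\frac2{\e_n}W(v_n)\,dx$ converges to a measure $\nu$ with
\begin{equation}\label{nu}
\tfrac12P(v,\cdot)\le\nu\le2P(v,\cdot).
\end{equation}
\end{lemma}

\begin{proof}
By Lemmas \ref{basic} and \ref{gamma} we may assume that all the limits exist, and the limit $\mu$ of the energy measures satisfies $\mu\ge P(v,\cdot)$.

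Let $B\Subset B'\Subset\Om$ be concentric discs, let $v'$ be a partition equal to $v$ outside $B$, and let $v_n'$ be a recovery sequence for $v'$ in $B'$. By averaging, $B'\setminus B$ contains an annulus of width $\e_n$ in which $v_n$ and $v_n'$ have energy $O(\e_n)$ and the mean of $|v_n-v_n'|$ tends to $0$. Since $W$ is uniformly continuous on $K$, linear interpolation across this annulus costs $o(1)$. Hence $\mu(B)\le P(v',B')$, and enlarging $B$ gives $\mu(B')\le P(v',B')$. So $v$ is minimizing and $\mu=P(v,\cdot)$.

Clearly $\nu\le2\mu$. Lemma \ref{gamma}, applied to $v_n$ with $\e_n/2$ in place of $\e_n$, gives $\mu\le\frac12(\mu-\frac12\nu)+\nu$, which implies the lower bound.
\end{proof}

Let $u$ be a bounded minimizing solution in a disc or in $\R^2$. Variations of the domain, which need no derivative of $W$, show that the symmetric tensor $(\frac12|\na u|^2+W(u))I-\na u^T\na u$ is divergence free. It is therefore the cofactor matrix of a Hessian. In other words, there is a function $\psi$, unique up to affine functions, with
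\begin{equation}\label{psi}
D^2\psi=\na u^T\na u+\big(W(u)-\tfrac12|\na u|^2\big)I .
\end{equation}
In particular $\Delta\psi=2W(u)\ge0$ and $\psi\in W^{2,p}_{loc}$ for all $p<\infty$.

\section{Persistence of the junction}\label{s:A}

In this section (H2) holds. Part (a) of the next lemma is the paired calibration argument of Lawlor and Morgan \cite{LM}.

\begin{lemma}\label{triod}
(a) Let $B$ be a disc, $c\in B$ and $T=T_\Theta(\cdot-c)$. Then $T$ is the only minimizer of $P(\cdot,B)$ among partitions with the same trace.

(b) There is $\eta>0$ such that every minimizing partition $v$ of $B_1$ with $\|v-T_\Theta\|_{L^1(B_1)}\le\eta$ equals $T_{\Theta'}(\cdot-c)$ in $B_{1/2}$, where $|c|,|\Theta'-\Theta|<\frac1{100}$.
\end{lemma}

\begin{proof}
We may take $\Theta=0$.

(a) Put $p_v=p_i$ on $\{v=a_i\}$, and let $\mathbf n_{ij}$ be the unit normal from phase $i$ into phase $j$. The flux of $p_v$ through $\pa B$ equals $\sum_{i<j}\int(p_j-p_i)\cdot\mathbf n_{ij}$, which is at most $P(v,B)$. Equality means that $\mathbf n_{ij}=(p_j-p_i)/\sigma_{ij}$, and it holds for $T$. Whenever it holds, $Dp_v$ is symmetric and nonnegative. Then $p_v$ is the gradient of a convex function, necessarily of the form $\max_i(p_i\cdot x+b_i)$. So $v$ is a translate of $T$, and the trace forces $v=T$.

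(b) Let $v_n\to T_0$ be minimizing partitions. It suffices to prove the conclusion along a subsequence. Put $\bar\sigma=\sigma_{12}+\sigma_{23}+\sigma_{31}$, and let $L_n(s)$ be the sum of the weights of the jumps of $v_n$ on $\pa B_s$. We may assume that the traces on almost every circle converge in $L^1$. Comparison with $T_0$ and the coarea formula then give $\limsup\int_0^rL_n\le\bar\sigma r$ for $r<1$.

A trace that takes all three values has weight $\bar\sigma$ if it has three jumps, and at least $\bar\sigma+c$ otherwise, by (H2). So for some $s\in(\frac34,1)$ and a subsequence, $v_n$ has exactly three jumps on $\pa B_s$ and $P(v_n,\pa B_s)=0$. The jumps converge to those of $T_0$.

Consider the map from $(c,\Theta')$ to the three jump points of $T_{\Theta'}(\cdot-c)$ on $\pa B_s$. Its differential at $0$ has the components $c\cdot\mathbf n_{i,i+1}+s\Theta'$, and is invertible because $\sum_i\sigma_{i,i+1}\mathbf n_{i,i+1}=0$. Thus $v_n$ has the trace of a triod close to $T_0$, and (a) applies.
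\end{proof}

We call $(x,R,\Theta)$ a \emph{junction disc} of $u$ if $u$ is a $K$-valued minimizing solution in $B_R(x)$ and $\|u(x+R\,\cdot)-T_\Theta\|_{L^1(B_1)}\le\eta$.

\begin{lemma}\label{step}
Let $0<\vt\le\frac14$. If $(x,R,\Theta)$ is a junction disc and $R\ge R_0(\vt)$, then there is a junction disc $(x',\vt R,\Theta')$ with
\begin{equation}\label{near}
|x'-x|\le R/100,\qquad|\Theta'-\Theta|\le1/100 .
\end{equation}
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $u_n$ with $x=0$, $\Theta=0$ and $R_n\to\infty$. By Lemmas \ref{comp} and \ref{triod}(b), a subsequence of $u_n(R_n\cdot)$ converges in $L^1(B_{1/2})$ to some $T_{\Theta'}(\cdot-c)$. Then $(R_nc,\vt R_n,\Theta')$ is as required for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Fix $\vt$ and put $R_l=\vt^{-l}R_0$. Let $g_n(R_n\cdot)$ be a recovery sequence for $T_0$ in $B_2$, with $\e_n=1/R_n$. Let $u_n$ minimize $J$ among maps equal to $g_n$ outside $B_{R_n}$. By Lemmas \ref{gamma} and \ref{triod}(a), $u_n(R_n\cdot)\to T_0$ in $L^1(B_2)$. So $(0,R_n,0)$ is a junction disc for large $n$, and Lemma \ref{step} gives junction discs $(x^n_l,R_l,\Theta^n_l)$ for $l=n,n-1,\dots,0$.

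Translate so that $x_0^n=0$; then $|x^n_l|\le R_l/75$. Add a common multiple of $2\pi$ to the angles so that $\Theta_0^n$ is bounded. By Lemma \ref{basic} and a diagonal argument we obtain an entire minimizing solution $u$ with junction discs
\[
(x_l,R_l,\Theta_l),\qquad |x_l|\le R_l/75,\qquad|\Theta_{l+1}-\Theta_l|\le1/100\qquad(l\ge0).
\]

Let $v$ be a limit of $u_{R_l}$ along a subsequence. For each $j\in\mathbb Z$, apply Lemma \ref{triod}(b) to the limit of the discs of index $l+j$. It shows that $v$ agrees in $B_{\vt^{-j}/3}$ with a triod centered in $B_{\vt^{-j}/30}$. Since $j$ is arbitrary, $v$ is a triod centered at $0$. Every radius is comparable to some $R_l$, so the same holds for every blow-down limit.

Choose a continuous $\chi$ with $\chi(a_1)=1$ and $\chi(a_2)=\chi(a_3)=0$. For large $R$, let $\Theta(R)$ be a continuous argument of the complex number $\int_{B_1}\chi(u_R)x\,dx\big/\int_{B_1\cap D_1}x\,dx$. Then \eqref{conv} holds. The case $j=0$ above shows that, for large $l$ and $R_{l-1}\le R\le R_l$, the angle $\Theta(R)$ is within $\frac1{50}$ of $\Theta_l$ modulo $2\pi$. By continuity,
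\begin{equation}\label{lift}
|\Theta(R)-\Theta_l|\le C\qquad\text{for }R_{l-1}\le R\le R_l .
\end{equation}

Finally, the gradient of $f_R=d(u_R(e^{\ii\Theta(R)}\cdot),a_i)$ is bounded by the energy density. So $f_R\to0$ in $W^{1,1}_{loc}(D_i)$ by Lemma \ref{comp}. The trace inequality on the segments $\{s\xi:\delta\le s\le1\}$, with $\delta>0$ arbitrary, gives \eqref{rays}.
\end{proof}

\section{Concentration of the gradient}\label{s:conc}

An absolute constant $\alpha_0\in(0,\frac18]$ will be fixed in the proof of Proposition \ref{conc}.

\begin{definition}
$W$ is \emph{tame} if there is $\beta\in(0,1]$ such that, for all small $\lam>0$, the set $\{W\le\lam\}$ is covered by at most $\lam^{-\alpha_0\beta}$ compact sets, called \emph{cells}, with this property: any two points of one cell are joined in $\{W\le\lam^\beta\}$ by a curve of length at most $1$.
\end{definition}

\begin{lemma}\label{tame}
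Each of the conditions a., b., c.\ of Theorem \ref{B} implies that $W$ is tame.
\end{lemma}

\begin{proof}
In case c., $\{W\le\lam\}$ consists of $N$ small star-shaped sets. In case b., take as cells the $N$ balls of radius $C\lam^{1/p}$ about the wells.

In case a., we use the following fact of semialgebraic geometry \cite[Chapter 4]{YC}. If $\Pi$ is a polynomial of degree less than $k$ on a closed cube of side $s$ in $\R^m$, then a set $\{\Pi\le t\}$ has at most $C(k,m)$ components in the cube, and two points of one component are joined in it by a curve of length at most $C(k,m)s$.

Cover $K$ by $C\lam^{-m/k}$ cubes of side $c\lam^{1/k}$, on each of which $W$ differs from a Taylor polynomial $\Pi$ by at most $\lam$. Take as cells the components of $\{\Pi\le2\lam\}$. They cover $\{W\le\lam\}$ and lie in $\{W\le3\lam\}$. So $\beta=\frac12$ works for $k_*=3/\alpha_0$.
\end{proof}

\begin{proposition}\label{conc}
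Let $W$ be tame and let $u$ be a bounded entire minimizing solution. There is $c>0$ such that, for large $R$,
\[
\big|\{x\in B_R:\ |\na u(x)|^2>R^{-1-c}\}\big|\le R^{2-c}.
\]
\end{proposition}

\begin{proof}
Let $K$ contain the range of $u$. Set
\[
\lam=1/\lfloor R^{1/16}\rfloor,\qquad\omega=\lam^{\beta/4},\qquad\ell=\lam^{-3},\qquad\rho=\lam^{-7},
\]
and note that $R^{-1/2}\le\lam^8$. Let $\hat W=(W-\lam/2)_+$, let $\hat d$ be the pseudodistance on $K$ defined like $d$ with $\hat W$ in place of $W$, and put $X=\frac12|\na u|^2+\hat W(u)$.

\smallskip
\emph{Step 1. Short connections.} Let $p,q\in K$ and $W(q)\le R^{-1/2}$. We claim that there is a path $g:[0,L]\to K$ from $p$ to $q$, with $L=C/\lam$ and $|g'|\le C$, such that
\begin{equation}\label{path}
\int_0^L\Big(\frac12|g'|^2+W(g)\Big)\le2\hat d(p,q)+\omega .
\end{equation}
Take a curve that realizes $\hat d(p,q)$ up to $\omega/8$. When it first meets a cell, replace it, up to its last visit to that cell, by a curve given by tameness. Continue with the remaining cells.

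The inserted arcs have total length at most $\lam^{-\beta/8}$ and lie in $\{W\le\lam^\beta\}$. On the retained arcs $W\ge\lam$, so $W+\lam\le4\hat W$. Hence the new curve satisfies
\[
\int\sqrt{2(W+\lam)}\,ds\le2\hat d(p,q)+\omega/2 .
\]
Run it with speed $\sqrt{2(W+\lam)}$. The energy is at most this integral, and the duration is at most $C/\lam$. Waiting at $q$ for the remaining time costs less than $\omega/2$.

\smallskip
\emph{Step 2. A comparison.} Choose a square grid of mesh $\rho$ on whose lines $u$ has total one-dimensional energy at most $CR/\rho$ in $B_{2R}$. This is possible by Lemma \ref{basic} and averaging. We consider only the squares $Q$ that meet $B_R$.

Fix $z\in K$ with $W(z)\le R^{-1/2}$ and put $f=\hat d(u,z)$, so that $|\na f|\le X$. Let $f_+(Q)$ and $f_-(Q)$ be the largest and the smallest of the means of $f$ on the four sides of $Q$. The trace and Poincar\'e inequalities give, with an absolute constant $C_0$,
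\begin{equation}\label{poin}
\int_Q|f-f_\pm(Q)|\le C_0\rho\int_QX .
\end{equation}
Let $\Om_t$ be the union of the squares with $f_+\le t$. Let $n(t)$ be the number of squares with $f_-\le t<f_+$, plus the number $O(R/\rho)$ of squares on the border of our family. Then $\pa\Om_t$ consists of at most $4n(t)$ sides. We claim that
\begin{equation}\label{cacc}
\int_{\Om_t}X\le48\,t\rho\,n(t)+C\omega R\qquad\text{for }\omega\le t\le1 .
\end{equation}

Let $q$ minimize $W$ on $\{\hat d(\cdot,z)\le2t\}$; then $W(q)\le R^{-1/2}$. Split $\pa\Om_t$ into segments $I$ of length $\ell$, and let $J_I$ be the energy of $u$ on $I$. Choose $x_I\in I$ at which both $f$ and $W(u)$ are at most three times their means over $I$.

On the rectangle of depth $L+1$ built on $I$ inside $\Om_t$, use the coordinate $s$ along $I$, measured from $x_I$, and the depth $h$. Define there
\[
v_0(s,h)=\begin{cases}u\big(\operatorname{sgn}(s)(|s|-\ell h)_+,\,0\big),&0\le h\le1,\\ g_I(h-1),&1\le h\le L+1,\end{cases}
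\]
where $g_I$ is the path of Step 1 from $u(x_I)$ to $q$. The energy of $v_0$ in the rectangle is at most
\[
C\ell^2J_I+\ell\big(2f(x_I)+4t+\omega\big).
\]
Put $v_0=q$ in the rest of $\Om_t$.

Jumps of $v_0$ and overlaps of rectangles occur only within distance $2L$ of the endpoints of the segments. Let $\chi$ be a cutoff equal to $1$ there and supported within distance $3L$ of the endpoints. Then $v=\chi u+(1-\chi)v_0$ is in $H^1$ and equals $u$ on $\pa\Om_t$. By Lemma \ref{basic}, the cutoff adds at most $CL^2+C\ell^2J_I$ per segment. We have $CL^2\le\ell\omega$ and $\sum_I\ell^2J_I\le C\lam R$. On each side, $\sum_I\ell f(x_I)\le3t\rho$. Therefore
\[
J(u,\Om_t)\le J(v,\Om_t)\le|\Om_t|W(q)+48\,t\rho\,n(t)+C\lam R .
\]

Where $f\le2t$ we have $W(u)\ge W(q)$, and so $\hat W(u)\le W(u)-W(q)$. Elsewhere this inequality fails by at most $R^{-1/2}$. By \eqref{poin}, $|\Om_t\cap\{f>2t\}|\le C\rho R/\omega$. The total error is at most $C\lam R/\omega\le C\omega R$, which proves \eqref{cacc}.

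\smallskip
\emph{Step 3. Decay in $t$.} Put $A(t)=\rho\int_0^tn$. By \eqref{poin}, $\rho(f_+-f_-)\le2C_0\int_QX$ for each square. Hence $A(1)\le CR$, and by \eqref{cacc}, for almost every $t\in[\omega,1]$,
\[
A(t)\le\rho\sum_{Q\subset\Om_t}(f_+-f_-)+t\rho\,n(t)\le C_1tA'(t)+C\omega R .
\]
Here $C_1=96C_0+1$ is absolute, and we fix $\alpha_0=1/(8C_1)$. The function $t^{-1/C_1}(A(t)-C\omega R)$ is nondecreasing, so $A(4\omega)\le C\omega^{1/C_1}R$. Choose $t\in[3\omega,4\omega]$ with $t\rho\,n(t)\le4A(4\omega)$. Then \eqref{cacc} and \eqref{poin} give
\begin{equation}\label{onecell}
\int_{\Om_t}|\na u|^2\le C\omega^{1/C_1}R,\qquad
\big|B_R\cap\{f\le\omega\}\setminus\Om_t\big|\le C\rho R/\omega\le CR^{3/2}.
\end{equation}

In each cell that meets $\{W\le R^{-1/2}\}$, choose a point $z$ of the intersection. The whole cell lies in $\{\hat d(\cdot,z)\le\omega\}$. There are at most $\omega^{-1/(2C_1)}\le R^{1/100}$ cells, and $|B_R\cap\{W(u)>R^{-1/2}\}|\le CR^{3/2}$. Summing \eqref{onecell}, we find that outside a subset of $B_R$ of measure $CR^{1.51}$ the integral of $|\na u|^2$ is at most $C\omega^{1/(2C_1)}R$. Chebyshev's inequality completes the proof.
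\end{proof}

\section{Proof of Theorem \ref{B}}\label{s:B}

By Lemma \ref{tame}, $W$ is tame. Let $\psi$ be given by \eqref{psi}, with $\psi(0)=0$, and put $\psi_R(x)=\psi(Rx)/R$. By Lemma \ref{basic}, $\int_{B_r(x)}|D^2\psi_R|\le Cr$ for all discs. So $\na\psi_R$ is bounded in $BMO$. By the John--Nirenberg and Morrey inequalities, there are linear functions $l_R$ such that
\begin{equation}\label{holder}
\psi_R-l_R\ \text{ is bounded in }C^{1/2}_{loc}(\R^2).
\end{equation}

\begin{lemma}\label{convex}
There is $c>0$ such that, for large $R$, all $|e|=1$ and all $0\le r\le R$,
\[
\psi(re)\le\frac rR\,\psi(Re)+R^{1-c}.
\]
\end{lemma}

\begin{proof}
We may take $e=(1,0)$. Let $G=[0,1]\times[-1,1]$. Subtracting an affine function from $\psi_R$, we get a function $\Psi$, bounded in $C^{1/2}(G)$, with $\Psi(0,0)=\Psi(1,0)=0$. We must bound $\delta=\max_{0\le s\le1}\Psi(s,0)$, and may assume $\delta>0$.

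For $L=C\delta^{-3}$, the H\"older bound gives $\Psi\le\delta/8+Lx_2^2$ on $\pa G$. Thus
\[
\Phi=\Psi-Lx_2^2+\tfrac\delta8x_1^2
\]
is at most $\delta/4$ on $\pa G$, and its maximum is at least $\delta$. The Alexandrov--Bakelman--Pucci estimate \cite[Lemma 9.2]{GT}, extended to $W^{2,2}$ by approximation, gives
\[
\delta^2\le C\int_\Gamma\det D^2\Phi,\qquad\Gamma=\{x\in G:\ D^2\Phi\le0\}.
\]
Since $\Delta\Psi\ge0$, on $\Gamma$ we have $0\le-\Delta\Phi\le2L$ and hence $\det D^2\Phi\le L^2$. So $|\Gamma|\ge c\delta^8$.

On $\Gamma$ we also have $\pa_{11}\Psi\le-\delta/4$. By \eqref{psi}, this forces $|\na u|^2\ge\delta/(2R)$ on $R\Gamma$. Proposition \ref{conc}, applied in $B_{2R}$, now bounds $\delta$ by a negative power of $R$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{B}]
Apply Lemma \ref{convex} with $r\ge R/2$ along a dyadic chain of radii. We get
\[
\psi_r(e)\le\psi_R(e)+Cr^{-c}\qquad\text{for }R\ge r\ge r_0 .
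\]
So $\psi_R(e)$ is bounded below, uniformly in $e$, and has a limit in $(-\infty,\infty]$. The lower bound and \eqref{holder} show that $l_R$ is bounded. Hence $\psi_R$ converges locally uniformly to a function that is homogeneous of degree one. Consequently $2RW(u_R)=\Delta\psi_R$ converges, without passing to a subsequence, to a measure $\nu$. In polar coordinates $\nu=dr\otimes\nu_0$, where $\nu_0$ is a finite measure on $\mathbb S^1$.

Every blow-down limit $v$ satisfies \eqref{nu} with this same $\nu$. The one-dimensional density of $\nu$ at $x\ne0$ is $\nu_0(\{x/|x|\})$. By \eqref{nu} and rectifiability, it is at least $\frac12\min_{i\neq j}\sigma_{ij}$ at $\nu$-almost every point. So $\nu_0$ is a finite sum of atoms, and $v$ is constant on each of the sectors they determine. This leaves finitely many possibilities for $v$. As $R\mapsto u_R$ is continuous and precompact in $L^1_{loc}$, the set of blow-down limits is connected. It is therefore a single point.
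\end{proof}

\section{A potential with long valleys}\label{s:pot}

Fix $k\ge2$. The next lemma, proved in Appendix \ref{app}, provides a valley $s\mapsto\gamma(s,\rho)$ of speed about $\rho$, a wall $H$ around it, a function $q$ that gives the height of its floor, and a function $f_S$ that recovers $s$. We write $\Lip f(w)=\limsup_{w'\to w}|f(w')-f(w)|/|w'-w|$.

\begin{lemma}\label{valley}
Let $\E=\C^{100(k+1)+1}$. There are $s_0\ge2$, a bounded Lipschitz map $\gamma:[s_0,\infty)\times[1,2]\to\E$, and nonnegative $C^k$ functions $H$ on $[1,2]\times\E$ and $q$ on $\E$, with the following properties.
\begin{enumerate}
\item[(i)] As $s\to\infty$, $\gamma\to0$ and $|\pa_s\gamma|\to\rho$ uniformly in $\rho$. Also $|\pa_\rho\gamma|\le s^{-c}$ and $H(\rho,\gamma(s,\rho))=0$.
\item[(ii)] $H+q$ vanishes exactly where $w=0$. For $|w|\ge3$, $H=|w|^2$ and $q=0$.
\end{enumerate}
Moreover, for every large $S$ there are a Lipschitz function $f_S:\E\to[s_0,S]$ with $f_S(\gamma(s,\rho))=\min(s,S)$, and an open neighborhood $\mathcal T_S$ of $\{H=0\}$, such that:
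\begin{enumerate}
\item[(iii)] If $(\rho,w)\notin\mathcal T_S$, then $H\ge cS^{-1/5}$ and $\Lip f_S(w)\le CS(\log S)^{1/10}\sqrt H$.
\item[(iv)] If $(\rho,w)\in\mathcal T_S$, then $\rho\Lip f_S(w)\le1+S^{-c}$, and $f_{S'}(w)=\min(f_S(w),S')$ for large $S'\le S$.
\item[(v)] If $(\rho,w)\in\mathcal T_S$ and $f=f_S(w)<S$, then $|w-\gamma(f,\rho)|\le S^{-c}$ and $|q(w)f\log f-1|\le1/f$.
\end{enumerate}
\end{lemma}

From now on the indices $i,j$ are taken modulo $3$. Let $W_0(y)=|y^3-1|^2$ on $\C$, with zeros $b_1,b_2,b_3$. Choose $\chi_i\in C_c^\infty(\C;[0,1])$, equal to $1$ near $b_i$ and with disjoint supports, and put $\rho_j=(1+\chi_j/10)^{1/2}$. For $u=(y,w_1,w_2,w_3)\in\C\times\E^3$ define $W(u)=W_0(y)+W_1(u)$, where
\[
W_1(u)=\sum_j\Big(H(\rho_j(y),w_j)+\frac12q(w_j)^2\Big)+\kappa\sum_i\chi_i(y)\big(q(w_{i+1})-10q(w_i)\big)^2 .
\]
The constant $\kappa\ge1$ will be fixed in Section \ref{s:C}.

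The target dimension is $m=600k+608\le1000k$. The potential is $C^k$ and vanishes exactly at $a_i=(b_i,0)$. Since $u\cdot W_u(u)\to\infty$ as $|u|\to\infty$, (H1) holds. We have $W\ge W_0$, with equality for $w=0$. So the surface tensions are those of $W_0$, and by symmetry they have a common value $\sigma$. The sectors $D_i$ have opening $2\pi/3$. We split the energy as $J=J^0+J^1$, with
\[
J^0=\int\Big(\frac12|\na y|^2+W_0(y)\Big),\qquad J^1=\int\Big(\frac12|\na w|^2+W_1(u)\Big).
\]

We next study the problem to which $J^1$ converges. For a map $\vp$ with values in $(0,\infty)^3$, and in the sector $D_i$, set
\begin{gather*}
Q(\xi)=Q_i(\xi)=|\xi|^2+\tfrac1{10}\xi_i^2\quad(\xi\in\R^3),\qquad V(\vp)=\tfrac12\sum_j\vp_j^{-2},\\
V_\kappa(\vp)=V(\vp)+\kappa\big(\vp_{i+1}^{-1}-10\vp_i^{-1}\big)^2,\qquad e_\kappa(\vp)=\tfrac12Q(\na\vp)+V_\kappa(\vp),\\
\Sigma_\kappa(\vp)_{ab}=Q(\pa_a\vp,\pa_b\vp)+\big(V_\kappa(\vp)-\tfrac12Q(\na\vp)\big)\delta_{ab},\qquad F_\kappa(\vp,\Om)=\int_\Om e_\kappa(\vp).
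\end{gather*}
Here $Q(\cdot,\cdot)$ is the bilinear form of $Q$, and $Q(\na\vp)=Q(\pa_1\vp)+Q(\pa_2\vp)$. An $\R^3$-valued map is \emph{constrained} if $\vp_i=10\vp_{i+1}$ in $D_i$ for each $i$. For constrained maps the term with $\kappa$ vanishes, and we drop the index $\kappa$. Let $\tau_i$ be the unit vector along the ray between $D_i$ and $D_{i+1}$, and put $\delta_0=3^{-1/2}-\frac12>0$.

\begin{lemma}\label{model}
There is a constrained map $\vp_*(x)=|x|^{1/2}\Phi(x/|x|)$, with $\Phi\in H^1(\mathbb S^1;(0,\infty)^3)$, that has the following properties.

(a) In $D_i$ we have $\Sigma(\vp_*)=\na g_i$, where $g_i(tx)=g_i(x)+v_i\log t$ for a vector $v_i\in\R^2$. For at least one $i$, $(v_i-v_{i+1})\cdot\tau_i>0$.

(b) For each $A$ there is $C_A$ with the following property. Given $r_0>0$, if $\kappa$ is large enough, then every minimizer $\vp$ of $F_\kappa$ in $B_{1/4}$ with $F_\kappa(\vp,B_{1/4})+\|\vp\|_{L^2(B_{1/4})}\le A$ satisfies, for $r_0\le r\le\frac15$,
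\begin{equation}\label{decay}
\int_{B_r}\Big(|e_\kappa(\vp)-e(\vp_*)|+|\Sigma_\kappa(\vp)-\Sigma(\vp_*)|+\frac{|\vp-\vp_*|}{r^{3/2}}\Big)\le C_Ar^{1+\delta_0}.
\end{equation}
\end{lemma}

\begin{proof}
Let $h\in H^1(\mathbb S^1;\R^3)$ be constrained. Each $\xi_i=h_{i+1}-h_i/10$ vanishes outside an arc of length $4\pi/3$, so $\int|\xi'|^2\ge\frac9{16}\int|\xi|^2$. Since $|\xi|\ge\frac9{10}|h|$ and $|\xi'|\le\frac{11}{10}|h'|$,
\begin{equation}\label{gap}
\int_{\mathbb S^1}Q(h')\ge\frac9{16}\cdot\frac{81}{121}\cdot\frac{10}{11}\int_{\mathbb S^1}Q(h)\ge\frac13\int_{\mathbb S^1}Q(h).
\end{equation}
Hence $\int_{\mathbb S^1}\big(\frac12Q(\Phi')-\frac18Q(\Phi)+V(\Phi)\big)$ has a minimizer $\Phi$ among positive constrained maps. Such maps exist: prescribe $(\Phi_i,\Phi_{i+1},\Phi_{i+2})=(100,10,1)$ at $\tau_i$ and interpolate linearly. Finite energy gives $\log\Phi_j\in W^{1,1}$, so $\Phi$ is bounded away from $0$.

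By \eqref{gap}, constrained maps $h\in H^1(B_r)$ satisfy
\begin{equation}\label{hardy}
\int_{B_r}|x|^{-2}|h|^2\le C\int_{B_r}|\na h|^2 .
\end{equation}
If in addition $h\in H^1_0(B_r)$, the Euler--Lagrange equation of $\Phi$, used on each circle, gives
\begin{equation}\label{EL}
\int_{B_r}\big(Q(\na\vp_*,\na h)+V'(\vp_*)\cdot h\big)=\int_0^r\frac d{dt}\Big(\frac{t^{1/2}}2\int_{\mathbb S^1}Q\big(\Phi,h(t\,\cdot)\big)\Big)dt=0 .
\end{equation}
The integrability and the vanishing of the term at $t=0$ follow from \eqref{hardy}.

(a) In $D_i$, $\vp_*$ is a smooth critical point of an autonomous functional for maps into the plane $\{\vp_i=10\vp_{i+1}\}$. As in \eqref{psi}, $\Sigma(\vp_*)$ is therefore a Hessian, and in particular a gradient $\na g_i$. It is homogeneous of degree $-1$, so $g_i(tx)-g_i(x)$ does not depend on $x$. This gives the formula for $g_i$, with the constant vector $v_i=\Sigma(\vp_*)(x)\,x$.

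The component of $v_i$ tangent to $\mathbb S^1$ is $\frac12Q_i(\Phi,\Phi')$. Integrating from $\tau_{i-1}$ to $\tau_i$ and summing over $i$, we obtain
\[
\sum_i(v_i-v_{i+1})\cdot\tau_i=\frac14\sum_i(Q_i-Q_{i+1})(\Phi(\tau_i))=\frac1{40}\sum_i\big(\Phi_i^2-\Phi_{i+1}^2\big)(\tau_i)>0 .
\]

(b) First let $\vp$ be constrained and minimize $F$ among constrained maps in each $B_r$, $r<\frac14$. Put $h=\vp-\vp_*$ and $b=V(\vp)-V(\vp_*)-V'(\vp_*)\cdot h$. Since $V$ is convex, $b\ge0$. For a cutoff $0\le\chi\le1$, compare $\vp$ with $\vp-t\chi h$ and let $t\downarrow0$. By convexity,
\[
\int\big(Q(\na\vp,\na(\chi h))+\chi(V(\vp)-V(\vp_*))\big)\le0 .
\]
Subtract \eqref{EL}, written for $\chi h$, and let $\chi$ tend to $\mathbf 1_{B_r}$. With \eqref{gap} this gives, for almost every $r$,
\[
D(r):=\int_{B_r}\big(Q(\na h)+b\big)\le\int_{\pa B_r}Q(h,\pa_rh)\le\frac{\sqrt3}2\,rD'(r).
\]
By \eqref{hardy}, $D(\frac14)\le C_A$. Hence $D(r)\le C_Ar^{1+2\delta_0}$. The integrand in \eqref{decay} is at most
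\[
C\big(|\na h|^2+b+|\na h||\na\vp_*|+|x|^{-3/2}|h|\big).
\]
So \eqref{hardy} and the Cauchy--Schwarz inequality give \eqref{decay} for all $r\le\frac15$.

Now let $\vp^\kappa$ be minimizers as in the statement, with $\kappa\to\infty$. A subsequence converges weakly in $H^1$ to a positive constrained map $\vp$ satisfying the same bound. For almost every $r$, along a further subsequence, the traces on $\pa B_r$ have bounded energy and converge uniformly in a compact subset of $(0,\infty)^3$. On that subset the penalty is comparable to the convex function $\kappa(\vp_i-10\vp_{i+1})^2$.

Let $\vp'$ be a constrained competitor for $\vp$ in $B_r$. Contract it onto $B_{r-t}$, and interpolate linearly in the remaining annulus between the traces of $\vp$ and $\vp^\kappa$. The annulus costs at most $Ct+o(1)$. Therefore $\limsup F_\kappa(\vp^\kappa,B_r)\le F(\vp',B_r)$, and $\vp$ is a constrained minimizer. The choice $\vp'=\vp$ shows that $\na\vp^\kappa\to\na\vp$ in $L^2(B_{1/5})$ and $V_\kappa(\vp^\kappa)\to V(\vp)$ in $L^1(B_{1/5})$. So \eqref{decay} holds for $r\ge r_0$ and large $\kappa$, with $C_A+1$ in place of $C_A$.
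\end{proof}

\section{The energy in the valleys}\label{s:limit}

In this section $\kappa$ is fixed. For large $R$ put
\[
\lam_R=\frac2{\log R},\qquad s_R=(\lam_RR)^{1/2},\qquad S=s_R(\log R)^{1/10}.
\]
Note that $\lam_R\log s_R\to1$. Along a sequence $R_n\to\infty$ we write $\lam_n$ and $s_n$. The \emph{amplitude} of $u$ at center $x$ and scale $R$ is the map $\vp$ with components
\[
\vp_j=f_S\big(w_j(x+R\,\cdot)\big)/s_R .
\]
Write $\na\vp_j=\xi_j+\zeta_j$, where $\zeta_j$ is the restriction of $\na\vp_j$ to the set $Z_j$ on which $(\rho_j(y),w_j)\notin\mathcal T_S$. If $J^1(u,x+R\Om)\le\Lambda\lam_RR$ and $R$ is large, then Lemma \ref{valley}(iii),(iv) and $\sqrt H|\na w_j|\le H+|\na w_j|^2$ give
\begin{equation}\label{split}
\|\xi_j\|_{L^2(\Om)}\le2\sqrt\Lambda,\qquad\|\zeta_j\|_{L^1(\Om)}\le C\Lambda(\log R)^{-4/5},\qquad|Z_j\cap\Om|\le R^{-1/2}.
\end{equation}
The same bounds hold on a circle, with respect to length, if the density of $J^1$ has integral at most $\Lambda\lam_R$ over the corresponding circle in the original variables.

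Conversely, the \emph{lift} of a positive map $\vp$ over a map $y$, at scale $R$, is given by $w_j(x)=\gamma\big(s_R\vp_j(x/R),\rho_j(y(x))\big)$. Let $B$ be a disc and suppose that
\begin{equation}\label{ycond}
J^0(y_n,R_nB)\le CR_n,\qquad (y_n(R_n\cdot),0)\to T_0\ \text{ in }L^1(B).
\end{equation}
If $\vp_n\to\vp$ in $H^1(B)$, with values in a compact subset of $(0,\infty)^3$, then by Lemma \ref{valley}(i),(v) the lifts $w_n$ of $\vp_n$ over $y_n$ satisfy
\begin{equation}\label{upper}
\limsup\,(\lam_nR_n)^{-1}J^1\big((y_n,w_n),R_nB\big)\le F_\kappa(\vp,B).
\end{equation}
Indeed $H$ vanishes on the lift, and the derivative in $\rho$ contributes only $O(R_n^{1-c})$.

\begin{proposition}\label{second}
Let $u_n=(y_n,w_n)$ be $K$-valued minimizing solutions in $B_{R_n/3}$, with amplitudes $\vp^n$ at center $0$ and scale $R_n\to\infty$. Suppose that
\[
u_n(R_n\cdot)\to T_0\ \text{in }L^1(B_{1/3}),\quad J^1(u_n,B_{R_n/3})\le\Lambda\lam_nR_n,\quad\|\vp^n\|_{L^1(B_{1/3})}\le C .
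\]
Then, along a subsequence, $\vp^n\to\vp$ in $L^1(B_{1/3})$, where $\vp$ minimizes $F_\kappa$ in $B_{1/4}$, and
\begin{align}
(\lam_nR_n)^{-1}J^1(u_n,B_{rR_n})&\to F_\kappa(\vp,B_r)&&\text{for }r\le\tfrac14,\label{econv}\\
\lam_n^{-1}R_n\,D^2\psi_n(R_n\cdot)&\to\Sigma_\kappa(\vp)&&\text{in }L^1_{loc}(D_i\cap B_{1/4}).\label{sconv}
\end{align}
Here $\psi_n$ is associated with $u_n$ by \eqref{psi}.
\end{proposition}

\begin{proof}
\emph{Step 1. Lower bound.} By \eqref{split}, we may assume that $\vp^n\to\vp$ in $L^1$ and almost everywhere, that $\vp\in H^1$, and that $\xi^n\rightharpoonup\na\vp$ in $L^2$. We may also assume that almost every point lies in only finitely many of the sets $Z^n_j$. Lemma \ref{valley}(v) then gives
\[
R_n\,q(w_{n,j}(R_n\cdot))/s_n\to1/\vp_j\in(0,\infty]\qquad\text{almost everywhere}.
\]
Let $\mu$ be a weak limit of the measures $\Om\mapsto(\lam_nR_n)^{-1}J^1(u_n,R_n\Om)$. By Lemma \ref{valley}(iv), lower semicontinuity and Fatou's lemma, $\vp$ is positive and $\mu\ge e_\kappa(\vp)\,dx$.

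\smallskip
\emph{Step 2. Competitors.} Consider the discs $B\Subset B_{1/3}$ with a given center. For almost every radius, $\vp$ has finite energy on $\pa B$, so it is continuous and positive there. Along a subsequence, $\vp^n\to\vp$ in $L^1(\pa B)$ and \eqref{split} holds on $\pa B$, with some other $\Lambda$.

Let $y_n'$ be uniformly bounded and satisfy \eqref{ycond}. Let $\vp'\in H^1(B)$ equal $\vp$ on $\pa B$ and take values in a compact subset of $(0,\infty)^3$. We claim that there are $w_n'$, equal to $w_n$ on $\pa(R_nB)$, with
\begin{equation}\label{glue}
\limsup\,(\lam_nR_n)^{-1}J^1\big((y_n',w_n'),R_nB\big)\le F_\kappa(\vp',B).
\end{equation}

Put $\ell=(\log R_n)^{-4/5}$. Apply the Calder\'on--Zygmund decomposition at height $1/\ell$ to the tangential component of $\zeta^n_j$ on $\pa B$. It selects arcs of total length at most $C\ell^2$. On each arc, modify $\vp^n_j$ by replacing this part of its derivative with its mean value, which keeps the values at the endpoints. The modified part is bounded by $2/\ell$ and has $L^1$ norm at most $C\ell$. So the resulting maps $\tilde\vp^n$ are bounded in $H^1(\pa B)$, and $|\tilde\vp^n-\vp^n|\le C\ell$. Hence $\tilde\vp^n\to\vp$ uniformly and in $H^{1/2}(\pa B)$.

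Add to $\vp'$ the harmonic extension of $\tilde\vp^n-\vp$. Contract the result onto the concentric disc of radius smaller by $1/R_n$, and extend it to $B$ constantly along rays. These maps converge to $\vp'$ in $H^1(B)$, so their lifts $\hat w_n$ over $y_n'$ satisfy \eqref{upper}. Their energy $J^1$ in the outermost annulus of $R_nB$ of width one is $o(\lam_nR_n)$.

In that annulus, let $w'_n$ interpolate linearly between $\hat w_n$ and the radial extension $\bar w_n$ of $w_n|_{\pa(R_nB)}$. Elsewhere put $w_n'=\hat w_n$. As $W_1$ is locally Lipschitz, the annulus costs at most
\[
o(\lam_nR_n)+C\int|\hat w_n-\bar w_n| .
\]
By Lemma \ref{valley}(i),(v), $|\hat w_n-\bar w_n|\le R_n^{-c}$ except over the selected arcs and the sets $Z^n_j$. So the integral is at most $CR_n(R_n^{-c}+\ell^2)$. Since $\ell^2=o(\lam_n)$, this proves \eqref{glue}.

\smallskip
\emph{Step 3. Strong convergence.} Taking $y_n'=y_n$ and using the minimality of $u_n$, we get $\mu(B)\le F_\kappa(\vp',B)$. Truncating the components of $\vp'$ extends this to all positive competitors, by dominated convergence. So $\vp$ is a minimizer and $\mu=e_\kappa(\vp)\,dx$, which gives \eqref{econv}.

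Put $G^n_j=R_n\na w_{n,j}(R_n\cdot)/s_n$. By Lemma \ref{valley}(iv), the matrices
\[
(G^n_j)^TG^n_j-(1+S^{-c})^{-2}\rho_j^2\;\xi^n_j\otimes\xi^n_j
\]
are nonnegative. As no energy is lost in Step 1, they tend to $0$ in $L^1(B_{1/4})$. For the same reason $\xi^n\to\na\vp$ in $L^2$ and $\lam_n^{-1}R_nW_1(u_n(R_n\cdot))\to V_\kappa(\vp)$ in $L^1$.

To obtain \eqref{sconv}, it remains to show that $J^0(y_n,R_nB)=o(\lam_nR_n)$ for discs $B\Subset D_i\cap B_{1/4}$. It suffices to find, in any subsequence, a further one along which this holds, and we may enlarge $B$ slightly. By Lemma \ref{comp} we can then assume that Step 2 applies, that the energy of $y_n$ on $\pa(R_nB)$ tends to $0$, and that $y_n\to b_i$ uniformly there.

Let $y_n'$ pass linearly from this trace to $b_i$ across an annulus of width one, and equal $b_i$ inside. Since $W_0$ is comparable to $|y-b_i|^2$ near $b_i$, we have $J^0(y_n',R_nB)\to0$. Now \eqref{glue} with $\vp'=\vp$ gives
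\[
J^0(y_n,R_nB)+J^1(u_n,R_nB)\le\lam_nR_n\big(F_\kappa(\vp,B)+o(1)\big),
\]
and the lower bound of Step 1 finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{s:C}

Put $\Lambda=F(\vp_*,B_1)+1$. We call a junction disc $(x,R,\Theta)$ \emph{good} if
\[
J^1(u,B_R(x))\le\Lambda\lam_RR
\]
and each component of the amplitude at center $x$ and scale $R$ is at most $\Lambda'$ on at least half of $B_1$. The constant $\Lambda'$ is fixed by the next lemma.

\begin{lemma}\label{start}
There is $\Lambda'\ge\max|\Phi|+1$, independent of $\kappa$, with the following property. For every $\kappa$ and every sequence $R_n\to\infty$ there are maps $u_n$ for which $(0,R_n,0)$ is good when $n$ is large.
\end{lemma}

\begin{proof}
Put $\vp_j'=\max(\vp_{*,j},t)$, with $t>0$ so small that $\vp'=\Phi$ on $\pa B_1$ and $F_\kappa(\vp',B_1)<\Lambda$. Let $g_n$ consist of a recovery sequence for the potential $W_0$ in $B_{2R_n}$ and the lift of $\vp'$ over it. By \eqref{upper}, $g_n(R_n\cdot)$ is a recovery sequence for $T_0$ in $B_2$. We take $K$ large enough to contain its values.

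Let $u_n=(y_n,w_n)$ minimize $J$ among maps equal to $g_n$ outside $B_{R_n}$. As in the proof of Theorem \ref{A}, $(0,R_n,0)$ is a junction disc and \eqref{ycond} holds with $B=B_1$. Comparison with the lift of $\vp'$ over $y_n$ gives the bound on $J^1$. The amplitude equals $\Phi$ on $\pa B_1$. So by \eqref{split}, its $L^1(B_1)$ norm is eventually bounded by a constant that depends only on $\Phi$ and $\Lambda$.
\end{proof}

To measure the orientation precisely we use $\psi$. Fix $i$ as in Lemma \ref{model}(a), and let $\mathbf n=\ii\tau_i$ be the normal from $D_i$ into $D_{i+1}$. Let $U_j$ be the disc of radius $\frac1{100}$ centered on the bisector of $D_j$ at distance $\frac18$ from $0$. For a junction disc $(x,R,\Theta)$, let $\mathbf p\in\C$ be the mean of $\na\psi$ over $x+Re^{\ii\Theta}U_{i+1}$ minus its mean over $x+Re^{\ii\Theta}U_i$. Define $\alpha(x,R,\Theta)$ as the argument of $\mathbf p/\mathbf n$ in $(\Theta-\pi,\Theta+\pi]$, or as $\Theta$ if $\mathbf p=0$.

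\begin{lemma}\label{turn}
There are $\vt\in(0,\frac14]$, $\kappa$ and $R_0$ with the following property. If $(x,R,\Theta)$ is good and $R\ge R_0$, then there is a good disc $(x',\vt R,\Theta')$ that satisfies \eqref{near} and
\begin{equation}\label{gain}
\alpha(x,R,\Theta)-\alpha(x',\vt R,\Theta')\ge\lam_R .
\end{equation}
\end{lemma}

\begin{proof}
In this proof $C$ and $O(1)$ are independent of $\vt$ and $\kappa$. By \eqref{split} and Poincar\'e's inequality, the amplitudes of a sequence of good discs with radii tending to infinity are precompact in $L^1(B_1)$. Their limits satisfy $\|\vp\|_{L^2(B_1)}\le C(\Lambda,\Lambda')$. Put $A=\Lambda+C(\Lambda,\Lambda')$. We will choose $\vt$ small in terms of $C_A$. Then $\kappa$ is given by Lemma \ref{model}(b) with $r_0=\vt/5$.

Suppose that no $R_0$ works, and take counterexamples $u_n$ with $R_n\to\infty$. Define the smaller junction discs as in the proof of Lemma \ref{step}. Translate and rotate so that they become $(0,\vt R_n,0)$; then $u_n(R_n\cdot)\to T_0$ in $B_{1/3}$. Proposition \ref{second} gives a limit $\vp$, which satisfies \eqref{decay} for $\vt/5\le r\le\frac15$. We show that the conclusions of the lemma hold for large $n$, which is a contradiction.

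\smallskip
\emph{Step 1. The smaller disc is good.} By \eqref{econv} and \eqref{decay},
\[
\frac{J^1(u_n,B_{\vt R_n})}{\lam_{\vt R_n}\vt R_n}\to\frac{F_\kappa(\vp,B_\vt)}\vt\le F(\vp_*,B_1)+C_A\vt^{\delta_0}.
\]
By Lemma \ref{valley}(iv), the amplitudes at scale $\vt R_n$ converge in measure to $\vt^{-1/2}\vp(\vt\,\cdot)$. By \eqref{decay}, this map is within $C_A\vt^{\delta_0}$ of $\vp_*$ in $L^1(B_1)$. Both requirements follow if $\vt$ is small.

\smallskip
\emph{Step 2. The rotation.} Let $\mathbf p_n$ and $\mathbf p_n'$ be the vectors associated with the larger and the smaller disc. After rescaling by $R_n$, the four averaging discs are fixed, and they are compactly contained in $D_i\cap B_{1/5}$ and $D_{i+1}\cap B_{1/5}$.

By \eqref{psi} and Lemma \ref{comp}, a subsequence of $\psi_n(R_n\cdot)/R_n$ converges in $W^{1,1}(B_{1/4})$, modulo affine functions. The limit is affine on each sector, and its Laplacian is $\nu$. So by \eqref{nu},
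\begin{equation}\label{plim}
\mathbf p_n\to t\mathbf n,\qquad\mathbf p_n'\to t\mathbf n,\qquad\sigma/2\le t\le2\sigma .
\end{equation}

By \eqref{sconv}, $\lam_n^{-1}\na\psi_n(R_n\cdot)$ converges locally in $D_j\cap B_{1/4}$, modulo constants, to a map $g$ with $\na g=\Sigma_\kappa(\vp)$. By \eqref{decay},
\[
\int_{D_j\cap B_r}|\na(g-g_j)|\le C_Ar^{1+\delta_0}\qquad\text{for }\vt/5\le r\le1/5 .
\]
Apply Poincar\'e's inequality on these sets and sum over dyadic $r$. It follows that the means of $g-g_j$ over the two averaging discs in $D_j$ differ by $O(1)$. By Lemma \ref{model}(a), the means of $g_j$ differ by $v_j\log(1/\vt)+O(1)$. Hence
\[
\lam_n^{-1}(\mathbf p_n-\mathbf p_n')\to(v_{i+1}-v_i)\log(1/\vt)+O(1).
\]
The differential of the argument at $t\mathbf n$ is $\xi\mapsto-\xi\cdot\tau_i/t$. In view of \eqref{plim}, the left side of \eqref{gain}, divided by $\lam_n$, has a limit not smaller than
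\[
\frac{(v_i-v_{i+1})\cdot\tau_i}{2\sigma}\log\frac1\vt-C .
\]
This exceeds $1$ if $\vt$ is small.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{C}]
Fix $\vt,\kappa,R_0$ as in Lemma \ref{turn}; this determines $W$. Repeat the proof of Theorem \ref{A}, starting from the maps of Lemma \ref{start} and using Lemma \ref{turn} in place of Lemma \ref{step}. Since $|\alpha-\Theta|\le\pi$ for every disc, summing \eqref{gain} gives
\[
\Theta^n_l-\Theta^n_0\ge\sum_{j=1}^l\frac2{\log R_0+j\log(1/\vt)}-2\pi .
\]
This inequality passes to the limit $n\to\infty$. So $\Theta_l\ge c\log l$ for large $l$, and \eqref{lift} gives $\Theta(R)\ge c\log\log R$ for large $R$. Being continuous, $\Theta$ takes every value modulo $2\pi$ along a sequence of radii tending to infinity.
\end{proof}

\appendix
\section{Proof of Lemma \ref{valley}}\label{app}

We use two constructions from \cite[Chapter VI, \S2]{St}. Let $Z$ be a compact subset of a Euclidean space, and let $d_Z$ be the distance from $Z$.

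First, there is a regularized distance, comparable to $d_Z$ and smooth off $Z$, whose derivatives of order $j$ are $O(d_Z^{1-j})$.

Second, let $f:Z\to\R$ have a nondecreasing modulus of continuity $\omega$. Its Whitney extension is smooth off $Z$, takes values between $\min f$ and $\max f$, and satisfies
\begin{equation}\label{whit}
|f(w)-f(z)|\le\omega(C|w-z|)\quad(z\in Z),\qquad|D^jf|\le C_j\,\omega(Cd_Z)\,d_Z^{-j}\quad(j\ge1).
\end{equation}

\smallskip
\emph{Step 1. The valley.} Put $\theta=\frac1{20(k+1)}$ and $n=5/\theta$, so that $\E=\C^n\times\C$. Write $w=(h,z)$. We start from a snowflake arc of the type considered by Assouad \cite{As}. Define $\Xi:[0,1]\to\C^n$ by
\[
\Xi_l(t)=\sum_{j\ge0,\ j\equiv l\ (\mathrm{mod}\ n)}2^{-j\theta}\big(e^{\ii2^jt}-1\big).
\]
Then $c|t-t'|^\theta\le|\Xi(t)-\Xi(t')|\le C|t-t'|^\theta$. To see this, choose $j$ with $\frac12<2^j|t-t'|\le1$ and split the sums at $j$. For the lower bound, the $j$-th term contributes at least $0.49\cdot2^{-j\theta}$, and the other terms of the same coordinate contribute at most $\frac3{31}2^{-j\theta}$.

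Let $s_0$ be large, and let $\Gamma$ be the piecewise affine interpolation of $s\mapsto\Xi(1/\log s)$ at the nodes $s_{l+1}=s_l+s_l^{-\theta/2}$. Then
\begin{equation}\label{interp}
|\Gamma'(s)|\le Cs^{-\theta/2},\qquad|\Gamma(s)-\Xi(1/\log s)|^{1/\theta}\le\frac{Cs^{-\theta/2}}{s\log^2s}.
\end{equation}
Define
\[
\zeta(s)=s^{-\theta/4}\exp\Big(\frac{\ii s^{1+\theta/4}}{1+\theta/4}\Big),\qquad\gamma(s,\rho)=\big(\Gamma(s),\rho\zeta(s)\big),
\]
and put $\Gamma(\infty)=0$, $\gamma(\infty,\rho)=0$. Since $|\zeta'|\to1$, the assertions of (i) about $\gamma$ hold. For large $s_0$ we have $|\gamma|\le1$.

For $s\le s'\le\infty$, \eqref{interp} gives
\[
\frac1{\log s}-\frac1{\log s'}\le C|\Gamma(s)-\Gamma(s')|^{1/\theta}+\frac{Cs^{-\theta/2}}{s\log^2s}.
\]
The derivative of $1/\log s$ is $-1/(s\log^2s)$. Distinguishing which term on the right is the larger, we find
\begin{equation}\label{sep}
\min(s',2S)-\min(s,2S)\le Cs^{-\theta/2}+CS\log^2S\;|\Gamma(s)-\Gamma(s')|^{1/\theta}.
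\end{equation}

\smallskip
\emph{Step 2. The functions $H$ and $q$.} Let $\hat d$ be the distance from the compact set $\{(\rho,\gamma(s,\rho)):1\le\rho\le2,\ s_0\le s\le\infty\}$, and let $\tilde d$ be the corresponding regularized distance. Let $\tau:\C^n\to[0,1]$ be the Whitney extension of $\Xi^{-1}$. Its modulus on the arc is $Ct^{1/\theta}$ and $1/\theta>k$, so $\tau\in C^k$ by \eqref{whit}. With a cutoff $\chi(w)$ equal to $1$ for $|w|\le2$ and to $0$ for $|w|\ge3$, set
\[
H=\chi\tilde d^{\,2k}+(1-\chi)|w|^2,\qquad q=\chi\,\tau(h)e^{-1/\tau(h)}.
\]
Both functions are $C^k$, and $H\ge c\min(1,\hat d)^{2k}$. We have $q(0)=0$, and $q>0$ on the valley by (v), which is proved below. This gives (i) and (ii).

\smallskip
\emph{Step 3. The function $f_S$.} Put $\delta=S^{-2\theta}$ and $\mathcal T_S=\{\hat d<\delta\}$. Let $\mathcal N$ be the set of $w$ such that $|w-\gamma(s,\rho)|\le\delta$ for some $\rho\in[1,2]$ and $s\in[s_0,\infty]$. We call any such $s$ a \emph{level} of $w$.

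By \eqref{sep}, if two points of $\mathcal N$ are at distance at most $\delta$, then their levels, truncated at $2S$, differ by at most $Cs^{-\theta/2}$, where $s$ is the smaller truncated level. For large $s_0$ this is a small fraction of the length $2\pi s^{-\theta/4}$ of one turn of $\zeta$.

If $w=(h,z)$ has a level $s\le2S$, then $z\ne0$. Let $s^*$ be the number nearest to $s$ at which $\zeta$ has the same argument as $z$. Then $|s^*-s|\le C\delta$, and by the preceding paragraph $s^*$ does not depend on the level chosen. Define $f_S(w)$ as $s^*$ truncated to $[s_0,S]$. If $w$ has a level $s\ge S+1$, put $f_S(w)=S$. The two definitions agree when both apply.

On $\mathcal T_S$, at levels $s\le2S$, we have $|z|=\rho s^{-\theta/4}+O(\delta)$. Hence
\[
|\na s^*|=\frac1{|z|\,(s^*)^{\theta/4}}=\frac{1+O(\delta S^{\theta/4})}\rho .
\]
At higher levels $f_S$ is locally constant. Since $s^*$ does not depend on $S$, (iv) follows.

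If $f_S(w)<S$, the level satisfies $s\le S+1$. By \eqref{whit}, \eqref{interp} and $\delta^{1/\theta}=S^{-2}$,
\[
\Big|\tau(h)-\frac1{\log s}\Big|\le\frac{Cs^{-\theta/2}}{s\log^2s},\qquad\text{so}\qquad e^{1/\tau(h)}=s+O(s^{-\theta/2}).
\]
Together with $|f_S(w)-s|\le C\delta$, this proves (v).

On $\mathcal N$, the function $f_S$ has the modulus of continuity
\[
\omega(t)=Ct/\delta+CS\min\big(1,\,t^{1/\theta}\log^2S\big).
\]
This follows from the definition of $s^*$ for $t\le\delta$, and from \eqref{sep} for $t\ge\delta$. Extend $f_S$ to $\E$ by Whitney's construction. Using \eqref{whit} and the inequality $\min(1,a)\le a^{\theta(k+1)}=a^{1/20}$, we get, outside $\mathcal T_S$,
\[
\Lip f_S(w)\le C/\delta+CS(\log S)^{1/10}\min(1,\hat d)^k .
\]
There $\hat d\ge\delta$. Since $1/\delta\le S\delta^k$ and $\delta^{2k}\ge S^{-1/5}$, this proves (iii). \qed

\end{document}
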